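# Uniqueness in law for two-phase diffusions and jump processes with rough interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a particle in $\mathbb R^d$ that follows one dynamics inside a set $D$ and another outside it. When both are uniformly elliptic diffusions with continuous coefficients, we prove that the law of the particle is uniquely determined, for every Borel set $D$ and in every dimension. The same holds for two non-degenerate symmetric stable processes with a common index. For isotropic stable processes with different indices, the larger index being used on an open set, we find a necessary and sufficient condition for uniqueness. We also show that two arbitrary Lévy processes can be glued along a uniformly continuous graph in exactly one way, from almost every starting point. The proofs rest on bilinear identities for the occupation measures of the two phases.

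**Keywords:** martingale problem, discontinuous coefficients, weak uniqueness, stable-like process, oscillating random walk.

## 1. Introduction

In many models of transport, a particle changes its way of moving when it passes from one region to another. It may cross the interface infinitely often in any time interval, so it cannot be constructed simply by joining pieces of trajectories. One describes it instead by a martingale problem with discontinuous coefficients. The basic question is whether this description determines its law.

For uniformly elliptic diffusions, solutions exist whenever the coefficients are bounded and measurable [Kry80]. They are unique in law if the diffusion matrix is continuous, or if $d\le2$ [SV79]. In dimension $d\ge3$, Nadirashvili showed that uniqueness can fail [Nad97] (see also [Saf99]). Some structure must therefore be imposed on the discontinuities.

Most positive results impose it on their geometry. Bass and Pardoux treated matrices that are constant on each of finitely many polyhedra [BP87], and Gao treated matrices that are continuous on each of two half-spaces [Gao93]. Safonov allowed discontinuities on a closed set of small Hausdorff dimension [Saf94], and further cases appear in [Kry04]. The $L^p$ theory of partially regular coefficients [KK07, Kry09] covers interfaces that are nearly flat at small scales. These theorems do not cover two arbitrary constant matrices separated by a general Lipschitz graph.

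Less is known for jump processes. Bass's uniqueness theorem for a stable index that varies in space requires the index to be Dini continuous [Bas88]. For discontinuous characteristics, Imkeller and Willrich [IW16] and Kühn [Küh20] prove existence. On the line, gluing at a threshold has been studied for spectrally negative processes [KL10, NY19]. We know of no general uniqueness theorem for two Lévy processes, even on two half-lines.

In this paper we restrict the number of phases to two, and show that geometric assumptions can then largely be dropped. For two diffusions, or two symmetric stable processes of the same index, uniqueness holds with no assumption at all on the interface. For different indices, it is equivalent to an approximation property in a fractional Sobolev space. For general Lévy processes, a continuous interface suffices, under conditions given below.

The main step is an inequality for the occupation measures of any process that switches between two symmetric Lévy dynamics. For two Brownian phases it is dual to Sobolevskii's acute angle inequality [Sob57], a classical $W^{2,2}$ estimate that Brezis and Evans applied to the Bellman equation with two operators [BE79]. That estimate alone does not give uniqueness in law, because Krylov's extension of Itô's formula requires $W^{2,d}$. We use the positivity of the occupation measures, as in [SV79, Chapter 7], to obtain a version that applies to every solution and to operators of different orders. To reach every starting point, we adapt the covering argument of Krylov and Safonov [KS79], which was used for jump processes in [BC10]. Without symmetry, we use an argument about supports, related to Kemperman's Wiener–Hopf analysis of the oscillating random walk [Kem74].

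Section 2 states the results, and Section 3 presents the method. Section 4 gives examples and an invariance principle, and Section 5 discusses the scope of the approach. The proofs of the theorems are in the appendices.

## 2. Model and main results

### 2.1. Model and notation

We write $|A|$ for Lebesgue measure, $B(z,r)$ for open balls, and $B_r=B(0,r)$. The Fourier transform is $\hat\mu(\xi)=\int e^{i\xi\cdot x}\mu(dx)$, and $H^s$ is the $L^2$ Sobolev space on $\mathbb R^d$. Filtrations satisfy the usual conditions.

Let $Y^1,Y^2$ be Lévy processes in $\mathbb R^d$, with generators $L_1,L_2$ and exponents given by $\mathbb E[e^{i\xi\cdot Y^j_t}]=e^{-t\psi_j(\xi)}$.

**Definition.** A *switching process* is a càdlàg adapted process $X$, together with a progressively measurable process $\theta$ with values in $[0,1]$, such that
$$
f(X_t)-\int_0^t\big(\theta_rL_1f+(1-\theta_r)L_2f\big)(X_r)\,dr \tag{1}
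$$
is a martingale for every $f\in C_c^\infty(\mathbb R^d)$.

- For a Borel function $\chi:\mathbb R^d\to[0,1]$, it *solves* $\mathrm{MP}(\chi)$ if $\theta_t=\chi(X_t)$.
- For an open set $D$, it is a *relaxed solution for* $D$ if $\theta_t=1$ when $X_t\in D$ and $\theta_t=0$ when $X_t\notin\overline D$.

Both conditions are required almost surely for almost every $t$.

By approximation, (1) is also a martingale for $f\in C_b^2$. Uniqueness always refers to the law of $X$. A problem is *well posed* if it has a unique solution from every starting point.

A relaxed solution may use any mixture of the two dynamics on $\partial D$. This is needed for existence in general, for instance when two drifts both point towards the interface. Every solution of $\mathrm{MP}(1_D)$ is a relaxed solution.

### 2.2. Two diffusions

For diffusions we allow each phase to have variable coefficients.

**Theorem 1.** *Let $Q_1,Q_2$ be continuous symmetric matrix fields on $\mathbb R^d$ with $\Lambda^{-1}I\le Q_j\le\Lambda I$. Let $\chi:\mathbb R^d\to[0,1]$ be Borel, let $b$ be a bounded Borel vector field, and set $Q=\chi Q_1+(1-\chi)Q_2$. Then, from every starting point, the equation*
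$$
dX_t=b(X_t)\,dt+Q(X_t)^{1/2}\,dW_t \tag{2}
$$
*has a weak solution, and this solution is unique in law.*

One may take $\chi=1_D$ for any Borel set $D$, even one whose boundary is all of $\mathbb R^d$. The fields $Q_1$ and $Q_2$ need not be close to each other.

### 2.3. Two stable processes

Suppose now that the phases are symmetric and stable:
$$
\psi_j(\xi)=\int_{S^{d-1}}|\xi\cdot e|^{\alpha_j}\,\mu_j(de),\qquad 0<\alpha_2\le\alpha_1\le2. \tag{3}
$$
Here $\mu_j$ is a finite symmetric measure not carried by a hyperplane, so $\psi_j(\xi)$ is comparable to $|\xi|^{\alpha_j}$. Set
$$
s=\frac{\alpha_1-\alpha_2}{2}.
$$

**Theorem 2.** *Assume (3).*

*(i) If $\alpha_1=\alpha_2$, then $\mathrm{MP}(\chi)$ is well posed for every Borel function $\chi:\mathbb R^d\to[0,1]$.*

*(ii) Suppose that $\alpha_1>\alpha_2$ and that $\mu_2$ dominates a positive multiple of surface measure. Let $D$ be open. Then $\mathrm{MP}(1_D)$ has a solution from every point. It is well posed if and only if*

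> **(S)** *every $v\in H^s$ that vanishes almost everywhere outside $D$ is a limit in $H^s$ of functions in $C_c^\infty(D)$.*

Part (i) allows singular jump measures, such as those of processes with independent stable coordinates. Part (ii) includes Brownian motion glued to an isotropic stable process. Condition (S) is mild, as Section 4 shows.

### 2.4. Two general Lévy processes

An open set has *continuous boundary* if, near each boundary point and in suitable orthonormal coordinates, it coincides with the region above the graph of a continuous function.

**Theorem 3.** *Assume one of the following:*

*(i) $Y^1,Y^2$ are arbitrary, and $D=\{(x',x_d):x_d>g(x')\}$ with $g$ uniformly continuous;*

*(ii) $Y^1,Y^2$ are symmetric, and $D$ has continuous boundary.*

*Then a relaxed solution for $D$ exists from every point, and it is unique from almost every point. If $Y^1_t$ and $Y^2_t$ have densities for all $t>0$, it is unique from every point outside $\partial D$.*

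No non-degeneracy or moment condition is needed in the first assertion. An exceptional set cannot be avoided: for $Y^1_t=t$, $Y^2_t=-t$ and $D=(0,\infty)$, there are several solutions from the origin.

## 3. Method of proof

Fix $\lambda>0$. For a switching process with initial law $\nu$, define the occupation measures
$$
m_1(G)=\mathbb E\int_0^\infty e^{-\lambda t}\theta_t1_G(X_t)\,dt,\qquad
m_2(G)=\mathbb E\int_0^\infty e^{-\lambda t}(1-\theta_t)1_G(X_t)\,dt,
$$
and set $m=m_1+m_2$. Taking $f(x)=e^{i\xi\cdot x}$ in (1) gives
$$
a_1\hat m_1+a_2\hat m_2=\hat\nu,\qquad\text{where } a_j=\lambda+\psi_j. \tag{4}
$$
The following lemma, proved in Appendix A, reduces uniqueness to the identification of $m$.

**Lemma 4.** *Consider $\mathrm{MP}(\chi)$, the relaxed problem, or equation (2), and suppose that it has a solution from every point. Let $N$ be the set of points from which two solutions have different measures $m$ for some $\lambda$.*

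*(i) The solution is unique from every point outside $N$.*

*(ii) If, for each $\lambda$, all solutions with standard Gaussian initial law have the same $m$, then $|N|=0$.*

For the rest of this section, suppose that both Lévy processes are symmetric. Then $a_j$ is real and $a_j\ge\lambda$. Set $w=a_1/a_2$, and let $\mathcal H_w$ be the space of real tempered distributions $v$ with $\hat v\in L^2(w\,d\xi)$. The formula
$$
\langle v_1,v_2\rangle=(2\pi)^{-d}\int\hat v_1\,\overline{\hat v_2}\,d\xi
$$
pairs $\mathcal H_w$ with $\mathcal H_{1/w}$. It agrees with the usual integral when $v_1,v_2\in L^2$, and when $v_1\in C_c^\infty$ and $v_2$ is a finite measure.

**Lemma 5.** *Let $m_1,m_2$ be finite non-negative measures, and set $F=a_1\hat m_1+a_2\hat m_2$. Let $K(\xi)=e^{-\delta|\xi|^2}$ with $\delta>0$, or $K(\xi)=(1+|\xi|^2)^{-\gamma}$ with $\gamma\ge0$. Then*
$$
\int K\,\big(w|\hat m_1|^2+w^{-1}|\hat m_2|^2\big)\,d\xi\le\int K\,\frac{|F|^2}{a_1a_2}\,d\xi .
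$$

*Proof.* Expanding the square gives
$$
\frac{|F|^2}{a_1a_2}=w|\hat m_1|^2+w^{-1}|\hat m_2|^2+2\operatorname{Re}\big(\hat m_1\overline{\hat m_2}\big). \tag{5}
$$
Every term is integrable against $e^{-\delta|\xi|^2}$. The integral of the last one is a positive multiple of
$$
\iint e^{-|x-y|^2/(4\delta)}\,m_1(dx)\,m_2(dy)\ge0 .
$$
This proves the Gaussian case. The case $\gamma=0$ follows by monotone convergence as $\delta\downarrow0$. For $\gamma>0$, integrate the Gaussian case against $\delta^{\gamma-1}e^{-\delta}\,d\delta$. ∎

In particular, for a given initial density $\nu\in L^2$, the pairs $(m_1,m_2)$ of all switching processes form a bounded subset of $\mathcal H_w\times\mathcal H_{1/w}$.

Let $(v_1,v_2)$ be the difference of two such pairs. Equation (4) gives $\hat v_2=-w\hat v_1$, so
$$
\langle v_1,v_2\rangle=-(2\pi)^{-d}\int w|\hat v_1|^2\,d\xi. \tag{6}
$$
The two pairs therefore coincide as soon as $\langle v_1,v_2\rangle\ge0$. For two solutions of $\mathrm{MP}(1_D)$, the measures $v_1$ and $v_2$ are carried by disjoint sets. In the symmetric cases, the hypotheses on $D$ serve to deduce from this that the pairing vanishes.

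## 4. Examples and an application

### 4.1. A discontinuous stable index

Theorem 2(ii) applies to the operator $-(-\Delta)^{\alpha(x)/2}$, where $\alpha=\alpha_1$ on an open set $D$ and $\alpha=\alpha_2$ elsewhere.

Condition (S) holds if $D$ has continuous boundary, by Lemma 7 below.

It also holds if $D^c$ has positive upper Lebesgue density at each of its points. Indeed, outside a set of zero $H^s$-capacity, every point is a Lebesgue point of the quasi-continuous version of $v\in H^s$ [AH96, Theorem 6.2.1]. If $v=0$ almost everywhere on $D^c$, this version therefore vanishes quasi-everywhere on $D^c$. Since $0<s<1$, such a function belongs to the closure of $C_c^\infty(D)$ [FOT11, Theorem 4.4.3].

Condition (S) fails if $D^c$ is a hyperplane and $\alpha_1-\alpha_2>1$, because the trace on the hyperplane is then continuous on $H^s$. Uniqueness fails in this case.

If $D$ is not open, existence can fail. Take $d=1$ and $\alpha_1-\alpha_2>1$, and let $D$ be a nowhere dense compact set of positive measure. For a solution, the measure $\bar m_1$ of Lemma 8 would have a continuous density vanishing outside $D$, so it would be zero. The solution would then be a translate of $Y^2$ that spends no time in $D$, which is impossible.

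### 4.2. Oscillating random walks

For $j=1,2$, let $\zeta^{n,j}$ be a random vector such that the sum of $n$ independent copies converges in law to $Y^j_1$. Let $D$ be open. Consider the Markov chain $S^n$, started at $x$, whose next step is distributed as $\zeta^{n,1}$ when it is in $D$ and as $\zeta^{n,2}$ otherwise. When $D$ is a half-line, this is the walk of [Kem74].

**Corollary 6.** *Under the assumptions of Theorem 3, and for almost every $x$, the process $(S^n_{\lfloor nt\rfloor})_{t\ge0}$ converges in law to the relaxed solution. In the well-posed cases of Theorem 2, if $|\partial D|=0$, it converges to the solution of $\mathrm{MP}(1_D)$ for every $x$.*

*Proof.* By the classical criterion for convergence of row sums [JS03, Chapter VII], $n\,\mathbb E[f(\cdot+\zeta^{n,j})-f]\to L_jf$ uniformly for $f\in C_c^\infty$. The compactness argument of Appendix A therefore applies to these chains. Every limit point is a switching process with $m_2(D)=0$ and $m_1(\overline D^{\,c})=0$, that is, a relaxed solution. This proves the first assertion.

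In the stable case, $m_1$ is absolutely continuous by Lemma 8. Hence $m_1(\partial D)=0$, and the limit solves $\mathrm{MP}(1_D)$. ∎

## 5. Discussion

Theorem 1 shows that a complicated interface does not by itself cause non-uniqueness. In particular, a counterexample of Nadirashvili's type cannot be built from two matrices, however they are arranged in space.

The estimates also apply to switching rules that depend on the whole past. For two stable phases with the same index, Lemma 8 gives
$$
\mathbb E\int_0^\infty t^ke^{-t}|f(X_t)|\,dt\le C\|f\|_{L^2}
$$
for every switching process. This is a Krylov-type inequality whose integrability exponent does not depend on the dimension.

The restriction to two phases is essential to our argument. With three phases, the analogue of (4) no longer determines one occupation measure from another, and (6) is lost. Our results concern laws only, and we make no claim about pathwise uniqueness for (2). Finally, Theorem 3 leaves aside non-symmetric phases separated by an interface that is only locally a graph.

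## Appendix A. General properties of switching processes

We identify a switching process with the law of $(X,T)$, where $T_t=\int_0^t\theta_r\,dr$. The path $X$ lies in Skorokhod space. The path $T$ lies in the compact space of non-decreasing 1-Lipschitz functions started at zero.

**Conditioning and concatenation.** For each problem in Lemma 4, the laws of solutions are characterised by countably many identities $\mathbb E[F]=0$, with $F$ bounded and Borel. They therefore form a Borel set.

If $X$ is a solution and $\tau$ is a finite stopping time, then the conditional law of the shifted process given $\mathcal F_\tau$ is almost surely that of a solution from $X_\tau$. Conversely, a solution stopped at a fixed time can be continued by any measurable family of solutions. The same holds for the class of all switching processes. These are standard properties of martingale problems; see [SV79, Sections 1.2 and 6.1] and [EK86, Section 4.5].

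**Compactness.** Choose $\varphi\in C_c^\infty(B_1)$ with $0\le\varphi\le1$ and $\varphi(0)=1$. Set
$$
\eta(r)=\max_j\big\|L_j[\varphi(\cdot/r)]\big\|_\infty ,
$$
which tends to zero as $r\to\infty$. For finite stopping times $\tau\le\tau'$, applying (1) to $\varphi((\cdot-X_\tau)/r)$ gives
$$
\mathbb P(|X_{\tau'}-X_\tau|\ge r)\le\eta(r)\,\mathbb E[\tau'-\tau]. \tag{7}
$$
This yields compact containment and Aldous's criterion. Thus the switching processes with a given initial law form a tight family.

For $f\in C_b$ and $\rho\in L^1(\mathbb R_+)$, the map $(X,T)\mapsto\int\rho(t)f(X_t)\,dT_t$ is bounded and continuous. Consequently, every limit point is a switching process, and the occupation measures converge weakly.

**Existence for continuous $\chi$.** On each interval $[l/n,(l+1)/n)$, run the Lévy process with exponent $\theta\psi_1+(1-\theta)\psi_2$, where $\theta=\chi(X_{l/n})$. If $\chi$ is continuous, every limit point as $n\to\infty$ solves $\mathrm{MP}(\chi)$.

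**Existence of relaxed solutions.** For an open set $D$, fix functions $\chi_n\in C_c(D)$ with values in $[0,1]$, such that each compact subset of $D$ is contained in $\{\chi_n=1\}$ for large $n$. A limit of solutions of $\mathrm{MP}(\chi_n)$ satisfies $m_2(D)=0$ and $m_1(\overline D^{\,c})=0$. It is therefore a relaxed solution.

*Proof of Lemma 4.* Write $J(P)=\int f\,dm$ for a law $P$. Let $\lambda$ range over the positive rationals and $f$ over a countable, uniformly dense subset of $C_c(\mathbb R^d)$. Then $N$ is the union of the sets $N_{\lambda,f}$ of points from which two solutions have different values of $J$. Each of these sets is analytic.

By the Jankov–von Neumann theorem, an analytic subset of a product of Polish spaces has a universally measurable selection [Kec95, Theorem 18.1]. We can thus choose solutions $P_x^+$ and $P_x^-$ from each $x$, in a universally measurable way, such that $J(P_x^+)>J(P_x^-)$ on $N_{\lambda,f}$ and $P_x^+=P_x^-$ elsewhere. Integrating these two families against the Gaussian law proves (ii).

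For (i), take a solution from $x\notin N$. Follow it until time $t$, and then continue with $P^+_{X_t}$ or with $P^-_{X_t}$. The two resulting solutions have the same value of $J$, so
$$
\mathbb E\big[J(P^+_{X_t})-J(P^-_{X_t})\big]=0 .
$$
It follows that $X_t\notin N$ almost surely.

For $y\notin N$, all solutions from $y$ have the same marginals $p_t(y,\cdot)$, by uniqueness of Laplace transforms and right-continuity. By conditioning, every solution from $x$ is then a Markov process with transition function $p_t$. This determines its law. ∎

## Appendix B. General Lévy phases

We prove Theorem 3. Existence was established in Appendix A. By Lemma 4, almost everywhere uniqueness follows once we identify $(m_1,m_2)$ for a standard Gaussian initial law $\nu$. Recall that $m_1$ is carried by $\overline D$ and $m_2$ by $D^c$.

### B.1. A global graph

Let $\nu'\in C_c^\infty$ be a probability density. Fix a relaxed solution for the reflected set $-D$, with the same two Lévy processes and with initial law $\nu'$. Denote its occupation measures by $m_1',m_2'$.

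Eliminating $a_1$ between the two equations (4) gives
$$
a_2(\hat m_1\hat m_2'-\hat m_2\hat m_1')=\hat m_1\hat\nu'-\hat m_1'\hat\nu .
$$
Let $U=\int_0^\infty e^{-\lambda t}\,\mathbb P(Y_t^2\in\cdot)\,dt$, so that $\hat U=1/a_2$. We obtain
$$
m_1*m_2'-m_2*m_1'=U*m_1*\nu'-U*m_1'*\nu. \tag{8}
$$
The right-hand side has a continuous density, which we call $\Phi$.

Let $\omega$ be the modulus of continuity of $g$. The measure $m_1*m_2'$ is carried by
$$
\overline D-D^c\subset\{h:h_d\ge-\omega(|h'|)\}.
$$
It therefore vanishes near $-te_d$ for every $t>0$, and (8) gives $\Phi(-te_d)\le0$. In the same way, $m_2*m_1'$ vanishes near $te_d$, so $\Phi(te_d)\ge0$. By continuity $\Phi(0)=0$, that is,
$$
(U*m_1*\nu')(0)=(U*m_1'*\nu)(0).
$$
The right-hand side does not depend on the choice of the solution for $D$. Since $\nu'$ is arbitrary, $U*m_1$ is determined. As $\hat U$ never vanishes, $m_1$ is determined, and so is $m_2$ by (4). This settles case (i).

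### B.2. Symmetric phases

Case (ii) uses the following approximation lemma.

**Lemma 7.** *Let $w$ be a positive, even, continuous function with $w(\xi+\xi')\le C(1+|\xi'|)^4w(\xi)$ for all $\xi,\xi'$. If $D$ has continuous boundary, then every $v\in\mathcal H_w$ supported in $\overline D$ is a limit in $\mathcal H_w$ of functions in $C_c^\infty(D)$.*

We first deduce case (ii). The function $\sqrt{\psi_j}$ is subadditive and $\psi_j(\xi)\le C(1+|\xi|^2)$. Hence
$$
a_j(\xi+\xi')\le C(1+|\xi'|)^2a_j(\xi),
$$
and $w=a_1/a_2$ satisfies the hypothesis of Lemma 7.

Let $(v_1,v_2)$ be the difference of the occupation measures of two relaxed solutions. Then $v_1$ is supported in $\overline D$, and $v_2$ annihilates $C_c^\infty(D)$. Lemma 7 gives $\langle v_1,v_2\rangle=0$, and (6) gives $v_1=v_2=0$.

*Proof of Lemma 7.* By Minkowski's inequality, multiplication by $\varphi\in C_c^\infty$ has norm at most $C\int(1+|\xi|)^2|\hat\varphi|\,d\xi$ on $\mathcal H_w$. If $\varphi=1$ near the origin, multiplication by $\varphi(\cdot/R)$ is thus bounded uniformly in $R\ge1$. It converges to the identity on Schwartz functions, which are dense, and hence on all of $\mathcal H_w$.

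Using this truncation and a partition of unity, we may assume that $v$ has compact support, either in $D$ or in a neighbourhood where $D$ is the region above a graph. In the second case, a small upward translate of $v$ has compact support in $D$. Translations and mollifications converge in $\mathcal H_w$ by dominated convergence, and the lemma follows. ∎

### B.3. Starting points outside the interface

Assume that both Lévy processes have densities, and let $x\notin\partial D$. Choose a ball around $x$ that lies in a single phase $j$, and let $\tau$ be its exit time. Up to time $\tau$, every solution from $x$ has the law of $x+Y^j$.

Since $|N|=0$, we have $X_t\notin N$ almost surely on $\{t<\tau\}$. Conditioning at time $t$ shows that $\int f\,dm$ is the same for all solutions, up to an error of at most $C\|f\|_\infty(t+\mathbb P(\tau\le t))$. Letting $t\to0$ gives $x\notin N$. This completes the proof of Theorem 3. ∎

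## Appendix C. Stable phases

We now prove Theorem 2. Under (3), we have $\mathcal H_w=H^s$ and $\mathcal H_{1/w}=H^{-s}$, with equivalent norms.

Fix an integer $k$ with $k\alpha_2>d/2$. Define $\bar m_1,\bar m_2$ in the same way as $m_1,m_2$, with $e^{-\lambda t}$ replaced by $t^ke^{-t}/k!$. We use three lemmas.

**Lemma 8.** *Assume (3). There is a constant $C$ such that every switching process satisfies*
$$
\|\bar m_1\|_{H^s}+\|\bar m_2\|_{H^{-s}}\le C .
$$

In the next two lemmas, the phases satisfy the assumptions of Theorem 2(i) or of Theorem 2(ii).

**Lemma 9.** *There is $c>0$ with the following property. If $A\subset\overline{B(z,r)}$ is compact and $|A|\ge|B(z,r)|/3$, then every switching process started in $\overline{B(z,r)}$ enters $A$ before leaving $B(z,2r)$ with probability at least $c$.*

**Lemma 10.** *If $\mathrm{MP}(\chi)$ has a solution from every point and $|N|=0$, then $N$ is empty.*

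The theorem is deduced from these lemmas in Section C.1. They are proved in Sections C.2–C.4.

### C.1. Proof of Theorem 2

**Equal indices.** Here $s=0$. Choose continuous functions $\tilde\chi_n$ with values in $[0,1]$ that converge to $\chi$ almost everywhere. Let $(X,T)$ be a limit of solutions $(X^n,T^n)$ of $\mathrm{MP}(\tilde\chi_n)$ from $x$.

Fix $0<t_0<t$. By Lemma 8 and (7),
$$
\mathbb E\Big|T^n_t-T^n_{t_0}-\int_{t_0}^t\tilde\chi_l(X^n_r)\,dr\Big|
\le C\|\tilde\chi_n-\tilde\chi_l\|_{L^2(B(x,R))}+t^2\eta(R).
$$
Let $n\to\infty$, then $l\to\infty$, and then $R\to\infty$. In the second limit we use that $X$ spends no time in null sets, again by Lemma 8. We obtain $T_t-T_{t_0}=\int_{t_0}^t\chi(X_r)\,dr$, so $X$ solves $\mathrm{MP}(\chi)$.

Now take two solutions with Gaussian initial law. The difference $v$ of their measures $m$ lies in $L^2$ by Lemma 5. We have $v_1=\chi v$ and $v_2=(1-\chi)v$, so
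$$
\langle v_1,v_2\rangle=\int\chi(1-\chi)v^2\ge0 .
$$
By (6), $v=0$. Lemmas 4 and 10 then give well-posedness.

**Different indices: existence.** Let $V_0$ be the closure of $C_c^\infty(D)$ in $H^s$. Let $V\supset V_0$ be the closed subspace of functions vanishing almost everywhere outside $D$. Condition (S) says that $V=V_0$.

Consider the relaxed solution constructed in Appendix A as a limit of solutions of $\mathrm{MP}(\chi_n)$. The approximating measures $\bar m_1^n$ are bounded in $H^s$. They have compact support in $D$, so they belong to $V_0$, and so does their weak limit $\bar m_1$.

Thus $\bar m_1(D^c)=0$. We also have $\bar m_2(D)=0$, so the limit solves $\mathrm{MP}(1_D)$. If its initial law has a density in $L^2$, the same argument with Lemma 5 shows that
$$
m_1\in V_0. \tag{9}
$$

**Sufficiency of (S).** For two solutions with Gaussian initial law, $v_1$ belongs to $V$, and $v_2\in H^{-s}$ annihilates $V_0$. If $V=V_0$, then $\langle v_1,v_2\rangle=0$. We conclude by (6) and Lemmas 4 and 10.

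**Necessity of (S).** Take $\lambda=1$ and an initial density $\nu\in C_c^\infty$. We construct a solution of $\mathrm{MP}(1_D)$ such that
$$
\langle v,m_2\rangle=0\quad\text{for all }v\in V. \tag{10}
$$

Fix $\varepsilon\in(0,1)$, and take solutions of $\mathrm{MP}(\varepsilon+(1-\varepsilon)\chi_n)$. Their occupation measures satisfy
$$
m_2^n\le\varepsilon^{-1}m_1^n,\qquad m_1^n(D^c)\le\varepsilon .
$$
Both sequences are therefore bounded in $L^2$, by Lemma 5. A limit as $n\to\infty$ is a switching process with $m_1(D^c)\le\varepsilon$, with $m_2(D)=0$, and with $m_2\in L^2$. The last two properties imply (10).

Now take a limit as $\varepsilon\to0$. The occupation measures converge weakly in $H^s\times H^{-s}$, so (10) is preserved. The limit satisfies $m_1(D^c)=0$ and $m_2(D)=0$, so it solves $\mathrm{MP}(1_D)$.

Suppose that the problem is well posed. Then the solution with initial law $\nu$ satisfies both (9) and (10). Let $v\in V$ be orthogonal to $V_0$ in $\mathcal H_w$. Dividing (4) by $a_2$, we get
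$$
\int\frac{\hat\nu}{a_2}\,\overline{\hat v}\,d\xi
=\int w\,\hat m_1\overline{\hat v}\,d\xi+\int\hat m_2\overline{\hat v}\,d\xi=0 .
$$
This holds for every probability density $\nu\in C_c^\infty$, so $v=0$. Hence $V=V_0$. ∎

### C.2. Regularity of the occupation measures

*Proof of Lemma 8.* Let $m_j^{(l)}$ be the occupation measures with time weight $t^le^{-t}/l!$. For $l=0$ they satisfy (4) with $\lambda=1$. For $l\ge1$, integration by parts in time gives
$$
a_1\hat m_1^{(l)}+a_2\hat m_2^{(l)}=\hat m_1^{(l-1)}+\hat m_2^{(l-1)}.
$$
For $0\le l\le k$, set $\gamma_l=(k-l)\alpha_2$ and
$$
I_l=\|m_1^{(l)}\|_{H^{s-\gamma_l}}+\|m_2^{(l)}\|_{H^{-s-\gamma_l}}.
$$
The product $a_1a_2$ is comparable to $(1+|\xi|^2)^{s+\alpha_2}$. Lemma 5 with $\gamma=\gamma_l$ therefore gives, for $l\ge1$,
$$
I_l\le C\,\|m_1^{(l-1)}+m_2^{(l-1)}\|_{H^{-s-\gamma_{l-1}}}\le C\,I_{l-1}.
$$
It also gives $I_0\le C\|\nu\|_{H^{-k\alpha_2}}$. This is bounded uniformly over probability measures $\nu$, because $k\alpha_2>d/2$. Hence $I_k\le C$. ∎

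### C.3. Hitting sets of positive measure

*Proof of Lemma 9.* If $X$ is a switching process, then $(X-z)/r$ becomes one when it is reparametrised by the clock
$$
\int_0^t\big(\theta_u r^{-\alpha_1}+(1-\theta_u)r^{-\alpha_2}\big)\,du .
$$
A hitting estimate for the unit ball therefore holds for every ball. Let $\tau$ be the exit time from $B_2$, and let $\sigma_A$ be the entrance time of $A$.

**Step 1: a barrier.** Set $h(x)=4-|x|^2$ and $\phi=h_+^p$. We claim that, for $p$ large,
$$
L_j\phi(x)\ge\phi(x)\qquad\text{for }\tfrac12\le|x|<2,\quad j=1,2. \tag{11}
$$
For a Brownian phase with covariance $Q$, this follows from
$$
L_j\phi=h^{p-2}\big(2p(p-1)\,x\cdot Qx-p\,h\operatorname{tr}Q\big).
$$

If $\alpha_j<2$, then $L_j\phi(x)$ is a positive constant times $\iint\Delta(r,e)\,r^{-1-\alpha_j}\,dr\,\mu_j(de)$, where
$$
\Delta(r,e)=\phi(x+re)+\phi(x-re)-2\phi(x).
$$
Write $h=h(x)$ and $q=p/h\ge p/4$. Since $h(x\pm re)=h-r^2\mp2r\,x\cdot e$, convexity gives
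$$
\Delta(r,e)\ge2(h-r^2)_+^p-2h^p\ge-2h^p\min(1,qr^2).
$$

By non-degeneracy, there is $\kappa>0$ such that $\mu_j\{e:|x\cdot e|\ge\kappa\}\ge\kappa$ whenever $|x|\ge1/2$. Take such a direction $e$, and let $2/(\kappa q)\le r\le4/(\kappa q)$. For $p$ large we have $r\le\kappa$, so one of the two values $h(x\pm re)$ is at least $h+\kappa r\ge h(1+2/p)$. Hence $\Delta(r,e)\ge h^p$ for these $r$ and $e$.

Integrating the two bounds gives
$$
L_j\phi(x)\ge h^p\big(cq^{\alpha_j}-Cq^{\alpha_j/2}\big),
$$
which proves (11).

Fix such a $p\ge3$. Then $\phi-L_j\phi\le C1_{B_{1/2}}$ on $B_2$, while $\phi\ge1$ on $\overline{B_1}$ and $\phi=0$ outside $B_2$. Applying optional stopping to $e^{-t}\phi(X_t)$, we find $c_0>0$ such that
$$
\mathbb E\int_0^\tau e^{-t}1_{B_{1/2}}(X_t)\,dt\ge c_0 \tag{12}
$$
for every switching process started in $\overline{B_1}$.

**Step 2: sets that almost fill the ball.** Suppose that $|B_1\setminus A|\le\varepsilon|B_1|$, where $\varepsilon\le1/2$ will be chosen below. Set $\pi=\mathbb P(\sigma_A<\tau)$.

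Times after $\sigma_A$ contribute at most $\pi$ to (12). By Lemma 8, for any $t_0>0$, the contribution of phase 1 before $\sigma_A$ is at most
$$
t_0+k!\,t_0^{-k}\,\bar m_1(B_1\setminus A)\le t_0+Ct_0^{-k}\sqrt\varepsilon .
$$
Choose $t_0$ and then $\varepsilon$ so that this is at most $c_0/4$. If $\alpha_1=\alpha_2$, the same bound holds for phase 2.

If $\alpha_1>\alpha_2$, we bound the contribution of phase 2 by counting jumps. The martingale property (1) implies that the jump measure of $X$ has compensator $(\theta_t\Pi_1+(1-\theta_t)\Pi_2)(dy)\,dt$, where $\Pi_j$ is the Lévy measure of $Y^j$ [JS03, Theorem II.2.42]. By the assumption on $\mu_2$, we have $\Pi_2(A-x)\ge c$ for all $x\in B_2$.

During $(0,\sigma_A\wedge\tau]$, at most one jump lands in $A$, and such a jump implies $\sigma_A<\tau$. Therefore
$$
c\,\mathbb E\int_0^{\sigma_A\wedge\tau}(1-\theta_t)\,dt\le\pi .
$$

In both cases (12) gives $c_0\le c_0/2+C\pi$. Thus $\pi\ge c_1$ for a constant $c_1>0$.

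**Step 3: enlarging the target.** Let $A\subset\overline{B_1}$ be compact, with $|A|>0$ and $|B_1\setminus A|>\varepsilon|B_1|$. Let $x\in B_1$ be a density point of $A$.

The balls $B((1-t)x,t)$, for $0<t\le1$, contain $x$ and lie in $B_1$. The proportion of their volume outside $A$ is continuous in $t$. It tends to zero as $t\to0$ and exceeds $\varepsilon$ at $t=1$, so it equals $\varepsilon$ for some $t$.

The balls obtained in this way cover almost all of $A$. By Vitali's lemma, we can choose finitely many disjoint ones, $B^1,\dots,B^n$, with total volume at least $3^{-d}|A|/2$. The compact set $A'=A\cup\bigcup_i\overline{B^i}$ then satisfies
$$
|A'|\ge(1+\varepsilon3^{-d}/2)\,|A|.
$$
The concentric double of each $B^i$ lies in $B_2$. Conditioning at time $\sigma_{A'}$ and applying Step 2 in the ball that has been reached, we obtain
$$
\mathbb P(\sigma_A<\tau)\ge c_1\,\mathbb P(\sigma_{A'}<\tau).
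$$
If $|A|\ge|B_1|/3$, a bounded number of such enlargements produces a set to which Step 2 applies. ∎

### C.4. From almost every point to every point

*Proof of Lemma 10.* Fix $\lambda>0$ and a Borel function $f$ with $0\le f\le\lambda$. Then $J(P)=\int f\,dm$ lies in $[0,1]$. Let $u^+(x)$ and $u^-(x)$ be the supremum and the infimum of $J$ over solutions from $x$. These functions agree outside $N$. They are Lebesgue measurable, by the selection made in the proof of Lemma 4.

Fix $z\in\mathbb R^d$, and set
$$
M_r=\sup_{B(z,r)}u^+,\qquad M=\lim_{r\downarrow0}M_r,\qquad M'=\lim_{r\downarrow0}\,\inf_{B(z,r)}u^- .
$$
Suppose that $M>M'$, and let $\ell=(M+M')/2$. For each $r$, one of the sets $\{u^+\le\ell\}$ and $\{u^-\ge\ell\}$ contains a compact set $A\subset B(z,r)$ with $|A|\ge|B(z,r)|/3$. Replacing $f$ by $\lambda-f$ if necessary, we may assume that the first case occurs along a sequence $r\to0$.

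Let $P$ be a solution started in $B(z,r)$. Let $\sigma$ be the first time it enters $A$ or leaves $B(z,2r)$. For $|\xi|=1/(2r)$, the function $\cos(\xi\cdot(x-z))$ is at least $\cos1$ on $B(z,2r)$, and $L_j$ multiplies it by $-\psi_j(\xi)$. Optional stopping therefore gives $\mathbb E\sigma\le Cr^{\alpha_2}$ for $r\le1$.

Fix $\rho>2r$, and consider the value of $J$ for the conditional law of the process after $\sigma$. It is at most $\ell$ when $X_\sigma\in A$, an event of probability at least $c$ by Lemma 9. It is at most $M_\rho$ when $X_\sigma\in B(z,\rho)$, and it never exceeds one. Together with (7), this gives
$$
J(P)\le M_\rho-c(M_\rho-\ell)+\big(\lambda+\eta(\rho/2)\big)Cr^{\alpha_2}.
$$
Take the supremum over $P$, let $r\to0$ along the sequence, and then let $\rho\to0$. We obtain $M\le M-c(M-\ell)$, a contradiction.

Hence $M=M'$, and in particular $u^+(z)=u^-(z)$. Since $z$, $f$ and $\lambda$ were arbitrary, $N$ is empty. ∎

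## Appendix D. Diffusions with variable coefficients

We prove Theorem 1. We use the following classical facts about bounded measurable coefficients with a uniformly elliptic diffusion matrix.

- Weak solutions exist from every point [Kry80, Theorem 2.6.1].
- Adding a bounded drift does not affect well-posedness [SV79, Section 6.4].
- The problem is well posed if, near each point, its coefficients agree with those of a well-posed problem [SV79, Theorem 6.6.1].
- If $X$ is a continuous martingale with $\Lambda^{-1}I\le d\langle X\rangle_t/dt\le\Lambda I$, and $\tau$ is its exit time from $B_2$, then $\mathbb E\int_0^\tau1_G(X_t)\,dt\le C|G|^{1/d}$ for every Borel set $G$ [Kry80, Section 2.2].

We may thus assume that $b=0$. Fix $x_0$, and replace $Q_j(x)$ by $Q_j(x_0)$ outside a small ball around $x_0$. By continuity and localisation, it suffices to treat
$$
Q=\chi\,Q_1(x_0)+(1-\chi)\,Q_2(x_0)+R,\qquad |R|\le\varepsilon:=\tfrac14\Lambda^{-2},
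$$
where $|R|$ is the Hilbert–Schmidt norm and $\Lambda^{-1}I\le Q\le\Lambda I$.

Set $a_j=\lambda+\frac12\xi\cdot Q_j(x_0)\xi$. Then
$$
\Lambda^{-2}\le w\le\Lambda^2,\qquad \frac{|\xi|^4}{4a_1a_2}\le\Lambda^2 .
$$
Take a solution with Gaussian initial law $\nu$, and set $m_1=\chi m$ and $m_2=(1-\chi)m$. In place of (4), we have
$$
a_1\hat m_1+a_2\hat m_2=\hat\nu-\tfrac12\,\xi\cdot\widehat{Rm}\,\xi. \tag{13}
$$

Let $g_\delta$ be the Gaussian density with covariance $\delta I$. Since $m\ge0$, we have $|g_\delta*(Rm)|\le\varepsilon\,g_\delta*m$ pointwise. Lemma 5 with $K=|\hat g_\delta|^2$ and Plancherel's identity give
$$
\|g_\delta*m\|_2^2\le4\Lambda^2\lambda^{-2}\|\nu\|_2^2+4\Lambda^4\varepsilon^2\|g_\delta*m\|_2^2 .
$$
The left-hand side is finite and $4\Lambda^4\varepsilon^2=1/4$. Letting $\delta\to0$ shows that $m\in L^2$.

Now let $v\in L^2$ be the difference of the measures $m$ of two such solutions. The functions $v_1=\chi v$ and $v_2=(1-\chi)v$ satisfy (13) with $\nu$ replaced by $0$ and $m$ by $v$. Moreover $\int v_1v_2\ge0$. Integrating the identity (5) for $v_1,v_2$ gives
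$$
\|v\|_2^2\le2\Lambda^4\varepsilon^2\|v\|_2^2 ,
$$
so $v=0$. By Lemma 4, $|N|=0$.

It remains to remove this null set. Lemma 9 holds for the class of continuous martingales with $\Lambda^{-1}I\le d\langle X\rangle_t/dt\le\Lambda I$. This is the Krylov–Safonov estimate [KS79]. It also follows from Section C.3: the class is stable under conditioning and Brownian scaling, the barrier (11) is uniform over it, and the fourth fact above replaces Lemma 8 in Step 2.

Solutions also satisfy (7), with $\eta(r)=Cr^{-2}$, and their mean exit time from a ball of radius $2r$ is at most $Cr^2$. The proof of Lemma 10 therefore applies and shows that $N$ is empty. Lemma 4(i) completes the proof. ∎

## References

[AH96] D. R. Adams and L. I. Hedberg. *Function Spaces and Potential Theory*. Springer, 1996.

[Bas88] R. F. Bass. Uniqueness in law for pure jump Markov processes. *Probab. Theory Related Fields*, 79:271–287, 1988.

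[BC10] R. F. Bass and Z.-Q. Chen. Regularity of harmonic functions for a class of singular stable-like processes. *Math. Z.*, 266:489–503, 2010.

[BE79] H. Brezis and L. C. Evans. A variational inequality approach to the Bellman–Dirichlet equation for two elliptic operators. *Arch. Rational Mech. Anal.*, 71:1–13, 1979.

[BP87] R. F. Bass and É. Pardoux. Uniqueness for diffusions with piecewise constant coefficients. *Probab. Theory Related Fields*, 76:557–572, 1987.

[EK86] S. N. Ethier and T. G. Kurtz. *Markov Processes: Characterization and Convergence*. Wiley, 1986.

[FOT11] M. Fukushima, Y. Oshima and M. Takeda. *Dirichlet Forms and Symmetric Markov Processes*. De Gruyter, second edition, 2011.

[Gao93] P. Gao. The martingale problem for a differential operator with piecewise continuous coefficients. In *Seminar on Stochastic Processes, 1992*, pages 135–141. Birkhäuser, 1993.

[IW16] P. Imkeller and N. Willrich. Solutions of martingale problems for Lévy-type operators with discontinuous coefficients and related SDEs. *Stochastic Process. Appl.*, 126:703–734, 2016.

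[JS03] J. Jacod and A. N. Shiryaev. *Limit Theorems for Stochastic Processes*. Springer, second edition, 2003.

[Kec95] A. S. Kechris. *Classical Descriptive Set Theory*. Springer, 1995.

[Kem74] J. H. B. Kemperman. The oscillating random walk. *Stochastic Process. Appl.*, 2:1–29, 1974.

[KK07] D. Kim and N. V. Krylov. Elliptic differential equations with coefficients measurable with respect to one variable and VMO with respect to the others. *SIAM J. Math. Anal.*, 39:489–506, 2007.

[KL10] A. E. Kyprianou and R. L. Loeffen. Refracted Lévy processes. *Ann. Inst. Henri Poincaré Probab. Stat.*, 46:24–44, 2010.

[Kry80] N. V. Krylov. *Controlled Diffusion Processes*. Springer, 1980.

[Kry04] N. V. Krylov. On weak uniqueness for some diffusions with discontinuous coefficients. *Stochastic Process. Appl.*, 113:37–64, 2004.

[Kry09] N. V. Krylov. Second-order elliptic equations with variably partially VMO coefficients. *J. Funct. Anal.*, 257:1695–1712, 2009.

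[KS79] N. V. Krylov and M. V. Safonov. An estimate for the probability of a diffusion process hitting a set of positive measure. *Dokl. Akad. Nauk SSSR*, 245:18–20, 1979.

[Küh20] F. Kühn. Existence of (Markovian) solutions to martingale problems associated with Lévy-type operators. *Electron. J. Probab.*, 25, 2020.

[Nad97] N. Nadirashvili. Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators. *Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)*, 24:537–549, 1997.

[NY19] K. Noba and K. Yano. Generalized refracted Lévy process and its application to exit problem. *Stochastic Process. Appl.*, 129:1697–1725, 2019.

[Saf94] M. V. Safonov. On a weak uniqueness for some elliptic equations. *Comm. Partial Differential Equations*, 19:943–957, 1994.

[Saf99] M. V. Safonov. Nonuniqueness for second-order elliptic equations with measurable coefficients. *SIAM J. Math. Anal.*, 30:879–895, 1999.

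[Sob57] P. E. Sobolevskii. On equations with operators forming an acute angle. *Dokl. Akad. Nauk SSSR*, 116:754–757, 1957.

[SV79] D. W. Stroock and S. R. S. Varadhan. *Multidimensional Diffusion Processes*. Springer, 1979.
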